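\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bx}{\mathbf{x}}

\begin{document}

\title[A decomposition group with restricted ramification]{On the decomposition group at $2$ in an extension of $\bQ(i)$ with restricted ramification}
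\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega$ be the maximal algebraic extension of $\bQ(i)$ unramified outside the primes $1+i$ and $2-i$. We prove that the absolute Galois group of $\bQ_2(i)$ injects into $\Gal(\Omega/\bQ(i))$. Chenevier and Clozel proved statements of this kind when ramification is allowed at all places above a second rational prime. Here $2+i$ is unramified, so no $\ell$-adic cyclotomic character with $\ell$ odd factors through $\Gal(\Omega/\bQ(i))$. The proof uses the $2$-adic geometry of three point covers and no automorphic forms.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field, $S$ a finite set of finite places of $K$, and $K_S$ the maximal algebraic extension of $K$ unramified at every finite place outside $S$. Let $v\in S$ be a place above a prime $p$. An embedding $K_S\to\bar K_v$ defines a homomorphism
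\[
\iota_v:\Gal(\bar K_v/K_v)\to\Gal(K_S/K).
\]
It is a basic question whether $\iota_v$ is injective, or equivalently whether $K_S$ is dense in $\bar K_v$. The question goes back to Greenberg and, in a weaker form, to Milne (see \cite{Ch}).

Chenevier (\cite{Ch}) proved injectivity for split places of CM fields, and Chenevier and Clozel (\cite{CC}) proved it for $K=\bQ$ and $\#S\geq 2$. In these results $S$ contains all the places above a prime $\ell\neq p$. Their method needs this hypothesis. They construct automorphic representations with a prescribed type at $v$, and recover the type from the associated $\ell$-adic Galois representations by local-global compatibility. When $p$ is the only rational prime invertible in the ring of $S$-integers, one has to work with $p$-adic representations, from which the type cannot be read off in this way. For the pro-$p$ analogue of the question, see \cite[Chapter X]{NSW}.

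We settle a case of the question in which $p$ is the only invertible prime.

\begin{thm}\label{main}
Let $K=\bQ(i)$ and $S=\{(1+i),(2-i)\}$. Then the map
\[
\Gal(\bar{\bQ}_2/\bQ_2(i))\to\Gal(K_S/K)
\]
is injective.
\end{thm}

By Krasner's lemma, this has the following consequence.

\begin{cor}\label{completion}
Every finite extension of $\bQ_2(i)$ is a completion of a finite extension of $\bQ(i)$ unramified outside $1+i$ and $2-i$.
\end{cor}

The theorem of Chenevier and Clozel gives these statements only after $2+i$ is added to $S$. We do not settle the question in general. In particular, we have not been able to remove $2-i$ from $S$, which would answer it for $K=\bQ$ and $S=\{2\}$ (see Remark \ref{last}).

The proof studies finite \'etale covers of $\bP^1\setminus\{0,1,\infty\}$ over the $S$-integers. The kernel of $\iota_v$ acts trivially on their $2$-adic cohomology. We start from a Latt\`es cover of degree five. Two multiplicative convolutions produce from it a cover which contains a Kummer cover of degree seven over a thin $2$-adic annulus. Using cyclotomic units we move this annulus to any finite number of prescribed positions. Over the resulting affinoid we lift Artin--Schreier equations from characteristic two. They can be chosen so that their coefficients involve any given element of the separable closure of the field of norms.

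Several of the ideas have a history. Covers with good reduction outside one prime and the units they produce were studied by Anderson and Ihara (\cite{AI}). Convolution of local systems is due to Katz (\cite{K2}), and we glue covers as in Raynaud's rigid patching (\cite{Ra}). Detecting Galois actions on the stable reductions of covers is a theme of the work of Tamagawa (\cite{Ta}) and Lepage (\cite{Le}). The passage to characteristic two is the theory of Fontaine and Wintenberger (\cite{Wi}).

\section{Three point covers with good reduction}

In this section, we fix notation and collect the operations on covers that we need.

Let $K$ and $S$ be as in Theorem \ref{main}. Put $\Omega=K_S$, and let $R$ be the ring of $S$-integers of $\Omega$. Every finite \'etale cover of $\Spec(R)$ is split. Fix an embedding $\Omega\subset\bar{\bQ}_2$ and put
\[
N=\Gal(\bar{\bQ}_2/\Omega\bQ_2).
\]
We have to show $N=1$. Let $C$ be the completion of $\bar{\bQ}_2$ and $k=\bar{\bF}_2$ its residue field. A bar over an integral element denotes its residue class. We use the structure theory of Berkovich curves (\cite{Be}). We write $D(a,r)$ for a closed disc, $\nu(a,r)$ for its Gauss point, and $\cH(\nu)$ for the completed residue field of a point $\nu$.

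Put $\cU=\bP^1_R\setminus\{0,1,\infty\}$, with coordinate $z$, and $U=\cU_C$. A finite \'etale cover $Y\to U$ is called \emph{good} if it is the base change of a finite \'etale cover $\cY\to\cU$. The fibre of $\cY$ over $-1\in\cU(R)$ is split. Hence every connected component of $\cY$ has a section and is geometrically connected. Finitely many good covers are therefore dominated by a good Galois cover whose automorphisms are defined over $R$.

Let $\nu$ be a point of type 2 of $U$, and let $t\in\cH(\nu)$ be the value of the coordinate. Let $C_\nu$ be a completed algebraic closure of $\cH(\nu)$. We denote by $N_\nu$ the kernel of the map from the absolute Galois group of $\cH(\nu)$ to $\pi_1(\cU)$. A finite extension of $\cH(\nu)$ fixed by $N_\nu$ is contained in $\cH(\tilde\nu)$ for a point $\tilde\nu$ above $\nu$ in some good Galois cover. For good covers $Y$ and $Y'$, we consider the curve
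\[
Y*_\nu Y'=\{(P,P')\in Y\times Y'\mid z(P')=t\,z(P)\}
\]
over $C_\nu$. It is defined over $\cH(\nu)$, and $z(P)$ makes it a finite \'etale cover of $\bP^1\setminus\{0,1,t^{-1},\infty\}$.

\begin{lem}\label{lisse}
Let $Y$ and $Y'$ be good covers and $n\geq 1$.
\begin{enumerate}
\item The group $N$ acts trivially on $H^1_c(Y,\bZ/2^n)$.
\item The group $N_\nu$ acts trivially on $H^1_c(Y*_\nu Y',\bZ/2^n)$.
\item Every \'etale double cover of $Y$ is a good cover of $U$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $T$ be $\Spec(R)$ or $\cU$. Let $f:\cZ\to T$ be a finite \'etale cover of the complement of finitely many disjoint sections in $\bP^1_T$. The cover is tame along these sections, since $T$ has generic characteristic zero. As $2$ is invertible on $T$, the sheaves $R^1f_!\bZ/2^n$ and $R^1f_*\bZ/2^n$ are locally constant and commute with base change (\cite[Expos\'e XIII]{SGA}, \cite[4.7]{K1}). This proves (1) and (2). It also identifies $H^1(Y,\bZ/2)$ with the global sections of $R^1f_*\bZ/2$ for $\cZ=\cY$. These sections lift to $H^1(\cY,\bZ/2)$, because each component of $\cY$ has an $R$-point. Hence (3) holds.
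\end{proof}

We call a polynomial $\theta\in R[z]$ \emph{admissible} if $\theta^{-1}(\cU)$ is contained in $\cU$ and is finite \'etale over $\cU$. For a good cover $Y$, the composite
\[
Y|_{\theta^{-1}(U)}\to\theta^{-1}(U)\to U
\]
is then a good cover, which we denote by $\theta_*Y$. The polynomials $1-z$ and $z^2$ are admissible, and composites of admissible polynomials are admissible.

Let $\cM$ be the multiplicative monoid generated by $2$ and the numbers $n(1-\zeta)$, where $n>1$ is a power of $2$ and $\zeta$ is a primitive $n$-th root of unity.

\begin{lem}\label{scale}
For every $m\in\cM$ there is an admissible polynomial $\theta_m$ such that $m^{-1}\theta_m$ is an isometric automorphism of the open disc $|z|<|2|$, and on this disc
\[
|m^{-1}\theta_m(z)-z|\leq|z^2/2|.
\]
\end{lem}
\begin{proof}
It suffices to arrange that $\theta_m(2z)\in 2m(z+z^2\cO_C[z])$. This condition is stable under composition. For the generators, take
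\[
\theta_2(z)=1-(1-z)^2,\qquad \theta_{n(1-\zeta)}(z)=1-(1-(1-\zeta)z)^n.
\]
These are admissible, as $2$ and $1-\zeta$ are units of $R$. They satisfy the condition because $|\binom{n}{j}/n|\leq|1/j|\leq|2|^{1-j}$.
\end{proof}

Let $\cO^+$ be the union of the rings $\bZ[\zeta+\zeta^{-1}]$ for $\zeta\in\mu_{2^\infty}$.

\begin{lem}\label{units}
Let $b\in\cO^+$ satisfy $|b|=1$. Then $b$ is congruent modulo $2$ to a quotient of two elements of $\cM$.
\end{lem}
\begin{proof}
Let $B=\bQ(\zeta+\zeta^{-1})$ contain $b$. The group generated by $\cM$ contains the cyclotomic units of $B$. A totally real Galois $2$-extension of $\bQ$ unramified outside $2$ has no quadratic subfield other than $\bQ(\sqrt2)$, so it is cyclic. Thus the only totally real quadratic extension of $B$ unramified outside $2$ is the next real cyclotomic field. That field is generated by the square root of a uniformizer, so its conductor does not divide $2$.

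It follows that the ray class group of $B$ modulo $2$ has odd order. Hence the class number $h$ of $B$ is odd, and the units surject onto the $2$-group $(\cO_B/2)^\times$. The cyclotomic units have index $h$ in the units (\cite[Theorem 8.2]{Wa}), so they also surject.
\end{proof}

The next two lemmas draw geometric conclusions from Lemma \ref{lisse}. In both, $(C',N')$ is either $(C,N)$ or $(C_\nu,N_\nu)$. In the first case $Z$ is a good Galois cover, and in the second $Z=Y*_\nu Y'$ for good Galois covers $Y$ and $Y'$. Let $\pi:\bar Z\to\bP^1_{C'}$ be its smooth compactification.

\begin{lem}\label{fix}
Let $a\in\Omega$ and $r\notin|2|^{\bQ}$. Suppose that $D(a,r)$ is contained in $\pi(Z)$, and that the connected components of $Z$ over the open disc $|z-a|<r$ have a degree which is not a power of $2$. Then $N'$ fixes every point of $Z$ above $\nu(a,r)$.
\end{lem}
\begin{proof}
Let $\Sigma$ be the set of these points. They are of type 3. Call a component of $\bar Z\setminus\Sigma$ inner if it lies over the open disc, and outer otherwise. Each point of $\Sigma$ is adjacent to exactly one inner and one outer component. For an inner component $W$, let $\Sigma_W$ be the set of points adjacent to it.

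We claim that $\#\Sigma_W\geq2$. Otherwise the Galois group of $W$ over the open disc is the decomposition group of a point of type 3. It is then an extension of a cyclic group of odd order by a $2$-group. An open disc has no non-trivial connected cyclic \'etale cover of odd degree. So the group is a $2$-group, contrary to our assumption.

A function $f:\Sigma\to\bZ/4$ defines a $\bZ/4$-torsor on $\bar Z$, by gluing trivial torsors across $\Sigma$ with transition $f$. This torsor is algebraic by GAGA and is trivialized at the points of $\bar Z\setminus Z$. We obtain an $N'$-equivariant homomorphism
\[
(\bZ/4)^\Sigma\to H^1_c(Z,\bZ/4).
\]
Every outer component meets $\bar Z\setminus Z$. Hence the kernel consists of the functions which are constant on each $\Sigma_W$. Let $\delta_P$ be the characteristic function of $P\in\Sigma$, and let $\sigma\in N'$. By Lemma \ref{lisse}, $\delta_{\sigma P}-\delta_P$ lies in the kernel. If $\sigma P\neq P$, this function takes the value $-1$ only at $P$, which contradicts the claim.
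\end{proof}

\begin{lem}\label{subquot}
Let $\Sigma$ be a finite $N'$-stable set of points of type 2 of $Z$, and let $\Gamma$ be the disjoint union of their smooth projective residue curves. Then $N'$ acts trivially on $H^1(\Gamma,\bZ_2)$.
\end{lem}
\begin{proof}
Take an $N'$-stable semi-stable model of $\bar Z$ whose vertex set contains $\Sigma$, and let $Z_0$ be its special fibre. The specialization map $H^1(Z_0,\bZ_2)\to H^1(\bar Z,\bZ_2)$ is injective, and the restriction $H^1(Z_0,\bZ_2)\to H^1(\Gamma,\bZ_2)$ is surjective. Since $H^1(\bar Z,\bZ_2)$ is a quotient of $H^1_c(Z,\bZ_2)$, we conclude by Lemma \ref{lisse}.
\end{proof}

\section{A Latt\`es cover}

In this section, we construct good covers in whose reduction the rational function
\[
\phi(V)=V+V^{-2}+V^{-4}\in k(V)
\]
appears. Since $\phi'=1$, it defines an \'etale cover of degree five of the affine line. A cover of a closed disc will be called \emph{of type $\phi$} if it is the generic fibre of a finite \'etale cover of the formal disc with special fibre $V\mapsto\lambda(\phi(V)+a)$, for some $\lambda\in k^\times$ and $a\in k$. This notion does not depend on the coordinate on the disc.

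\begin{prop}\label{lattes}
There is a good cover $L$ of degree five which is of type $\phi$ over $D(2i,|4|)$.
\end{prop}
\begin{proof}
Let $E$ be the elliptic curve $y^2=x^3-x$ over $R$, with $\bZ[i]$ acting on the Lie algebra through the inclusion $\bZ[i]\subset R$. The function $z=1-x^2$ makes $E\setminus E[2]$ a Galois \'etale cover of $\cU$ with group $\langle i\rangle$. The isogeny $2-i$ is \'etale, because $2-i\in R^\times$. Its quotient by $\langle i\rangle$ gives a good cover $L$ of degree five.

Let $\cE$ be the smooth model of $E$ over $\cO_C$. Its special fibre $E_0$ is supersingular, and $\langle i\rangle$ acts faithfully on $E_0$. The quotient $\cE/\langle i\rangle$ is a smooth model of the $z$-line with special fibre $E_0/\langle i\rangle$. The complement of the residue class of $z=\infty$ in this model is a closed disc $D$.

The $3$-division polynomial of $E$ is $3x^4-6x^2-1$. Thus the two orbits of points of order three give the points $z=\pm2/\sqrt3$. They lie in distinct residue classes of $D$, since $E[3]$ injects into $E_0$. So $D=D(2/\sqrt3,|4|)$. This disc contains $2i$, because $(1/\sqrt3-i)(1/\sqrt3+i)=4/3$ and the two factors differ by $2i$.

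We may identify $E_0$ with $y^2+y=x^3+x$. This curve has the automorphism $(x,y)\mapsto(x+1,y+x)$ of order four, which preserves the group $E_0(\bF_2)$ of order five. All automorphisms of order four of $E_0$ are conjugate. So we may assume that $i$ is this automorphism or its inverse, and that the kernel of $2-i$ is $E_0(\bF_2)$. Then $V=x^2+x$ is a coordinate on $E_0/\langle i\rangle$. By V\'elu's formula (\cite{Ve}), an $x$-coordinate on $E_0/E_0(\bF_2)$ is
\[
X=x+\frac1{x^2}+\frac1{(x+1)^2}=x+V^{-2}.
\]
A coordinate on its quotient by $\langle i\rangle$ is $X^2+X=\phi(V)$.
\end{proof}

The disc in this proposition does not contain any of $0,1,\infty$. We use a first convolution to move $\phi$ to a disc centred at $0$.

\begin{prop}\label{centred}
There are a good Galois cover $Y$ and a point of $Y$ above $\nu(0,|4|)$ whose residue field contains an element $V$ with
\[
\overline{z/4}=\lambda(\phi(V)+a)
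\]
for some $\lambda\in k^\times$ and $a\in k$.
\end{prop}
\begin{proof}
Put $e=4(1+i)\in\cM$. Since $\theta_2(2i+h)=e+(2-4i)h-h^2$, the polynomial $\theta_2$ maps $D(2i,|4|)$ isomorphically onto $D'=D(e,|\sqrt2e|)$. By Lemma \ref{scale}, $\theta_e$ maps $D'$ isomorphically onto $D_1=D(e^2,|\sqrt2e^2|)$. On the other hand, $z^2$ maps $D'$ with degree two onto the smaller disc $D_2=D(e^2,|2e^2|)$. Put
\[
Y_1=(\theta_e)_*(\theta_2)_*L,\qquad Y_2=(z^2)_*(\theta_2)_*L.
\]
Then $Y_1$ has a component $W$ of type $\phi$ over $D_1$, and $Y_2$ has a component of degree ten over $D_2$.

Let $\nu=\nu(1,|\sqrt2|)$. Let $\hat Y_j$ be the Galois closure of $Y_j$ and put $Z=\hat Y_2*_\nu\hat Y_1$. Choose $r\notin|2|^{\bQ}$ with $|2e^2|<r<|\sqrt2e^2|$. The components of $Z$ over $|z-e^2|<r$ have degree divisible by five. By Lemma \ref{fix}, $N_\nu$ preserves every component of $Z$ over $D(e^2,r)$.

The disc $t\cdot D(e^2,r)$ lies in a single residue class of $D_1$ over $C_\nu$. So $W$ splits over it into five discs, and each of them is the image of a component of $Z$ over $D(e^2,r)$. Thus $N_\nu$ fixes the five points of $W$ above $te^2$. They are therefore rational over $\cH(\tilde\nu)$, for a point $\tilde\nu$ above $\nu$ in some good cover. By reduction, the residue field of $\tilde\nu$ contains an element $V$ with
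\[
\overline{(t-1)/\sqrt2}=\lambda(\phi(V)+a).
\]
Push this cover forward by $(1-z)^4$ and take the Galois closure. The assertion then holds with $V^4$, $\lambda^4$ and $a^4$.
\end{proof}

\section{Tame covers of annuli}

In this section, we show that a second convolution has tame monodromy. We begin with a computation in characteristic two.

\begin{lem}\label{cartier}
Let $a\in k$ and let $c$ be an indeterminate. The curve
\[
\phi(V)+a=c\,(\phi(W)+a)
\]
over $k(c)$ is geometrically irreducible. Let $X$ be its smooth projective model over an algebraic closure of $k(c)$. Then the inertia group at $c=1$ acts on $H^1(X,\bF_2)$ through a group of order divisible by seven.
\end{lem}
\begin{proof}
The projection to the $W$-line has degree five, with a point of ramification index four over $W=\infty$. If the curve were reducible, one component would be the graph of an automorphism of $\bP^1$ carrying $\phi+a$ to $c(\phi+a)$. This automorphism fixes $0$ and $\infty$, and comparing coefficients gives $c^5=1$. So the curve is geometrically irreducible.

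Put $\epsilon=1+c$ and
\[
F=V+V^{-2}+V^{-4}+c(W+W^{-2}+W^{-4})+\epsilon a.
\]
We work over an algebraic closure of $k((\epsilon))$, with $\epsilon$ of valuation one. Consider Laurent polynomials $h=\sum h_{ij}V^{-i}W^{-j}$, where $i,j\geq0$ and $i+j\leq3$, and the differentials $\omega_h=h\,dW/(VW)$ on the curve. The map $h\mapsto\omega_h$ is injective, since the Newton polygon of $h$ is too small for $F$ to divide it. We have $\partial F/\partial V=1$. So by the formula of St\"ohr and Voloch (\cite{SV}), $\omega_h$ is fixed by the Cartier operator if $h^2$ is the sum of those terms of $Fh$ in which both exponents are even. Writing $x=h_{00}$, $y=h_{20}$ and $y'=h_{02}$, this condition reads
\begin{gather*}
x^2=\epsilon ax+h_{10}+ch_{01},\qquad y^2=x+y,\qquad y'^2=c(x+y'),\\
h_{10}^2=x+\epsilon ay+h_{30}+ch_{21},\qquad
h_{01}^2=cx+\epsilon ay'+h_{12}+ch_{03},\\
h_{30}^2=y,\quad h_{12}^2=cy,\quad h_{21}^2=y',\quad h_{03}^2=cy',\quad h_{11}^2=cy+y'.
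\end{gather*}
The last two lines determine all the $h_{ij}$ in terms of $x,y,y'$. With $s=y+c^2y'$, the fourth power of the first equation becomes
\begin{equation}\label{octic}
x^8=\epsilon^4a^4x^4+(1+c^6)x^2+(1+c^5)s+\epsilon^2a^2s^2.
\end{equation}

For $x$ of positive valuation, the second and third equations are solved by $y=\sum_{n\geq0}x^{2^n}$ and $y'=\sum_{n\geq0}c^{1-2^n}x^{2^n}$. Then
\[
s=\sum_{n\geq0}(1+c^{3-2^n})x^{2^n}=\epsilon^2x+\epsilon x^2+\epsilon c^{-1}x^4+\cdots,
\]
and all coefficients are divisible by $\epsilon$. After this substitution, \eqref{octic} is a power series equation over $k[[\epsilon]]$. The coefficients of $x$, $x^2$, $x^4$ and $x^8$ in it have valuations $3$, $4$, $2$ and $0$. For $x^2$ we use the identity $(1+c^6)+(1+c^5)\epsilon=c\epsilon^4$. By the Newton polygon, there is a solution $x$ of valuation $3/7$. Let $\omega$ be the corresponding differential.

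Some element $\tau$ of a Sylow $7$-subgroup of the inertia group moves $x$, and hence $\omega$. Being fixed by the Cartier operator, $\omega$ has at most simple poles, with residues in $\bF_2$. The poles lie over $W=0,\infty$. Each of these fibres has at most five points, so $\tau$ fixes them pointwise. Thus $\tau\omega-\omega$ is a regular differential fixed by the Cartier operator. If $\tau$ fixed it, we would get $\tau^2\omega=\omega$, which is impossible for an element of a pro-$7$ group that moves $\omega$. The regular differentials fixed by the Cartier operator form the dual of $H^1(X,\bF_2)$, and the lemma follows.
\end{proof}

\begin{prop}\label{annulus}
There are a good cover and $\eta>0$ such that $z/4-1$ has a seventh root on the inverse image of the annulus
\[
A=\{|2|^{2\eta}\leq|z/4-1|<1\}.
\]
\end{prop}
\begin{proof}
Let $Y$ be as in Proposition \ref{centred}, and let $P$ be the point given there. Let $Y'$ be the Galois closure of $(\theta_4)_*Y$. By Lemma \ref{scale}, there is a point $P'$ of $Y'$ above $\nu(0,|16|)$ whose residue field contains a solution of $\overline{z/16}=\lambda(\phi(V)+a)$, with the same $\lambda$ and $a$.

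Put $\nu=\nu(0,|4|)$. The residue field of $\cH(\nu)$ is $k(c)$ with $c=\overline{t/4}$. The points $P$ and $P'$ lift canonically to $C_\nu$, and multiplication by $t$ carries $\nu(0,|4|)$ to $\nu(0,|16|)$. So the set $\Sigma$ of points of $Y*_\nu Y'$ lying over both $P$ and $P'$ is finite, non-empty and Galois-stable. The union $\Gamma$ of its residue curves has a Galois-equivariant finite map to the curve $X$ of Lemma \ref{cartier}.

The group $H^1(X,\bZ_2)$ is torsion-free, so it injects into $H^1(\Gamma,\bZ_2)$ by the trace. By Lemma \ref{subquot}, $N_\nu$ acts trivially on it and on its quotient $H^1(X,\bF_2)$. Hence there is a good Galois cover whose residue fields above $\nu$ contain the extension of $k(c)$ cut out by $H^1(X,\bF_2)$. By Lemma \ref{cartier}, every zero of $c-1$ on the corresponding residue curves has order divisible by seven.

The inverse image in this cover of a sufficiently thin annulus $r<|z/4-1|<1$ is a disjoint union of open annuli, one for each of these zeros. On such an annulus, with coordinate $T$, we can write $z/4-1=\gamma T^{7j}(1+h)$ with $\gamma\in C^\times$ and $|h|<1$. This function is a seventh power.
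\end{proof}

We fix $\eta$ as in the proposition. Decreasing it, we assume that $\eta\leq1/4$ is a power of $1/2$.

\begin{cor}\label{many}
Let $B$ be a finite subset of $\cO^+$. There are a good Galois cover $Y$ and an affine coordinate $u$ on the $z$-line, defined over $\bQ(\mu_{2^\infty})$, with the following properties. The disc $|u|<|2|^{-\eta}$ is contained in $U$, and for each $b\in B$ the function $u-b$ has a seventh root on the inverse image in $Y$ of
\[
A_b=\{|2|^{\eta}\leq|u-b|<|2|^{-\eta}\}.
\]
\end{cor}
\begin{proof}
Choose $\beta\in\cO^+$ with $|\beta|=|2|^\eta$. By Lemma \ref{units}, there are $d\in\cM$ and $m_b\in\cM$ with $m_b/d\equiv1+\beta b$ modulo $2$ for all $b\in B$. Put
\[
u=\beta^{-1}\Big(\frac z{4d}-1\Big).
\]
On the disc $|u|<|2|^{-\eta}$ we have $|z|=|4d|$, so this disc lies in $U$. Lemma \ref{scale} gives, on $A$, the estimate
\[
\Big|\beta\,(u-b)\circ\theta_{m_b}-\frac{m_b}d\Big(\frac z4-1\Big)\Big|\leq|2|<\Big|\frac z4-1\Big|.
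\]
Thus $\theta_{m_b}$ maps $A$ isomorphically onto $A_b$, and the pull-back of $u-b$ is $z/4-1$ times a seventh power. Push the cover of Proposition \ref{annulus} forward by each $\theta_{m_b}$, and take a good Galois cover $Y$ dominating the results. Then $u-b$ has a seventh root on one component of $Y$ over $A_b$, and hence on all of them.
\end{proof}

\section{Artin--Schreier equations in characteristic two}

In this section, we construct the equations which will detect the action of $N$.

Let $C^\flat$ be the tilt of $C$. Let $\varepsilon\in C^\flat$ be a compatible system of primitive $2$-power roots of unity, and put
\[
\varpi=\varepsilon+\varepsilon^{-1},\qquad k_0=\bF_2((\varpi)).
\]
The group $N$ acts faithfully on $C^\flat$ and trivially on $k_0$. The separable closure $k_0^{\mathrm{sep}}$ is dense in $C^\flat$ (\cite{Wi}).

Let $n$ be a power of $2$, and let $G=\sum G_ju^j=\prod_{b\in B}(u-b)$, where $B$ is a subset of $\varpi\bF_2[[\varpi]]$ with $n$ elements. We denote by $H$ the set of solutions $\bx=(x_1,\ldots,x_n)$ in $C^\flat$ of
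\begin{equation}\label{system}
x_j=\sum_{l=1}^nG_{8l-j}\,x_l^8\qquad(1\leq j\leq n).
\end{equation}
It is a finite $\bF_8$-vector space, stable under $N$. Put
\[
u=w^{-7},\qquad y=w^{-n}\prod_{b\in B}(1-bw^7)^{1/7}.
\]
Then $y$ converges for $0<|w|\leq1$, and $y^7=G$. For $\bx\in H$, let $f_{\bx}(u)$ be the polynomial part of $G\sum_lx_l^8u^{-8l}$, and set
\[
g_{\bx}=yf_{\bx}(u),\qquad \xi_{\bx}=y\sum_{j=1}^nx_ju^{-j}.
\]
These expressions are $\bF_8$-linear in $\bx$. The equations \eqref{system} say that
\begin{equation}\label{tail}
\xi_{\bx}^8+\xi_{\bx}=g_{\bx}+\tau_{\bx},\qquad \tau_{\bx}\in yu^{-n-1}C^\flat[u^{-1}].
\end{equation}

\begin{prop}\label{detect}
Let $\alpha\in k_0^{\mathrm{sep}}$ be non-zero. Then $G$ can be chosen with the following two properties.
\begin{enumerate}
\item There is $\bx\in H$ with $x_1\in k_0^\times\alpha$.
\item If $\bx\in H$ and $T^2+T=g_{\bx}$ has a solution $T\in C^\flat\langle w,w^{-1}\rangle$, then $x_1=0$.
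\end{enumerate}
\end{prop}
\begin{proof}
The $\bF_8$-span $M$ of the conjugates of $\alpha$ is the set of roots of an equation
\[
X=\sum_{s=1}^da_sX^{8^s},\qquad a_s\in k_0.
\]
Define $j_1=1$ and $j_{s+1}=8j_s-1$. Choose a finite subgroup of $\varpi\bF_2[\varpi]$ of order $n>j_{d+1}$. The monic polynomial $G^0$ with these roots is additive, and its linear coefficient $\gamma$ is non-zero. For $\lambda\in k_0^\times$, put
\[
G=G^0+\sum_{s=1}^de_su^{j_{s+1}},\qquad e_s=a_s\lambda^{1-8^s}\gamma^{-(8^s-8)/7}.
\]
If $|\lambda|$ is large, then $G$ has $n$ distinct roots in $\varpi\bF_2[[\varpi]]$ by Hensel's lemma, and
\begin{equation}\label{large}
|\gamma x^7|>1\quad\text{for all non-zero }x\in\lambda M.
\end{equation}

The only term of $G$ with exponent congruent to $1$ modulo $8$ is $\gamma u$. The terms with exponent congruent to $7$ are the $e_su^{j_{s+1}}$. So the equations \eqref{system} with indices $j_1,\ldots,j_d$ are
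\[
x_1=\sum_{s=1}^de_sx_{j_s}^8,\qquad x_{j_{s+1}}=\gamma x_{j_s}^8\quad(1\leq s<d).
\]
Their solutions correspond, through $x_1$, to the elements of $\lambda M$. Each solution extends to an element of $H$. Indeed, the remaining equations have the form $\mathbf v-\Phi(\mathbf v)=\mathbf v_0$, where $\Phi$ is semilinear for the eighth power map, and $1-\Phi$ is surjective over an algebraically closed field. This proves (1), and shows that $x_1\in\lambda M$ for all $\bx\in H$.

Suppose that $T^2+T=g_{\bx}$. Then $T^8+T=g_{\bx}+g_{\bx}^2+g_{\bx}^4$. Grade the ring by the exponent of $w$ modulo $7$. The eighth power preserves degrees, and the three terms on the right have the distinct degrees $-n$, $-2n$ and $-4n$. Thus the component $T_1$ of $T$ of degree $-n$ satisfies $T_1^8+T_1=g_{\bx}$. Write
\[
T_1=y\sum_{j\in\bZ}t_ju^{-j}.
\]
Comparing the coefficients of $yu^{-j_{s+1}}$, we find $t_{j_{s+1}}=\gamma t_{j_s}^8$ for all $s\geq1$. Since $t_j\to0$, this forces $|\gamma t_1^7|<1$.

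Now write $T_1+\xi_{\bx}=\sum\beta_jw^j$. Its degree modulo $7$ is non-zero, so $\beta_0=0$. By \eqref{tail}, we have $\beta_j=\beta_{j/8}^8$ for $j\leq6n$, where $\beta_{j/8}=0$ if $8\nmid j$. Hence $\beta_j=0$ for all $j\leq6n$. Dividing by $y$, we obtain $t_1=x_1$. Thus $|\gamma x_1^7|<1$, and $x_1=0$ by \eqref{large}.
\end{proof}

\section{The decomposition group}

In this section, we prove Theorem \ref{main}.

Let $a\mapsto a^\sharp$ be the multiplicative map $C^\flat\to C$. It is $N$-equivariant, preserves absolute values, and induces a surjective ring homomorphism $\cO_{C^\flat}\to\cO_C/2$. We apply it to Laurent series coefficient by coefficient. For the supremum norm on a circle, we have
\begin{equation}\label{sharp}
\begin{split}
\|(f+f')^\sharp-f^\sharp-f'^\sharp\|&\leq|2|\max(\|f\|,\|f'\|),\\
\|(ff')^\sharp-f^\sharp f'^\sharp\|&\leq|2|\,\|f\|\,\|f'\|.
\end{split}
\end{equation}
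Moreover, every Laurent series $T$ over $C$ converging on the circle lies within $|2|\,\|T\|$ of some $f^\sharp$.

Fix a non-zero $\alpha\in k_0^{\mathrm{sep}}$. Choose $G$ as in Proposition \ref{detect}, and $\bx\in H$ with $x_1\in k_0^\times\alpha$. By \eqref{tail}, there is $\rho>1$ in $|2|^{\bQ}$ such that $\|\tau_{\bx}\|<1$ on the circle $|u|=\rho$. Let $\Lambda\geq1$ be a bound for the norms of $y$, $f_{\bx'}$, $g_{\bx'}$ and $\xi_{\bx'}$, for all $\bx'\in H$, on the two circles $|u|=1$ and $|u|=\rho$.

We now apply a high power of the inverse of Frobenius to all coefficients, and take the corresponding roots of $\rho$ and $\Lambda$. This preserves \eqref{tail}, the inequality $\|\tau_{\bx}\|<1$ and Proposition \ref{detect} (2), and it commutes with $N$. Keeping the notation, we may assume that
\[
|2|\Lambda^{10}<1,\qquad |2|^{\eta/7}\Lambda<1,\qquad \rho<|2|^{-\eta},
\]
and that $|b-b'|>|2|^\eta$ for distinct $b,b'\in B$. Now $x_1$ is a $2$-power root of an element of $k_0^\times\alpha$. The first inequality ensures that all the errors from \eqref{sharp} below have norm less than one.

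Each $b\in B$ is a power series over $\bF_2$ in a $2$-power root of $\varpi$. So there is $\tilde b\in\cO^+$ with $\tilde b\equiv b^\sharp$ modulo $2$. Apply Corollary \ref{many} to the set of the $\tilde b$. With the coordinate $u$ given there, consider the connected affinoid
\[
Q=\{|u|\leq\rho,\ |u-\tilde b|\geq|2|^\eta\text{ for all }b\in B\}\subset U.
\]
Let $\tilde Q\to Q$ be the \'etale cover $\tilde y^7=\prod_b(u-\tilde b)$. It is dominated by the restriction of the good cover $Y$ of the corollary. Since $n$ is prime to seven, $\tilde Q$ is connected. Over each of the circles $|u|=1$ and $|u|=\rho$ it is a circle with coordinate $w$, where
\[
u=w^{-7},\qquad \tilde y=w^{-n}\prod_b(1-\tilde bw^7)^{1/7}.
\]
Put $\tilde g=\tilde yf_{\bx}^\sharp(u)\in\cO(\tilde Q)$. Then $|\tilde g|\leq\Lambda^2$ on $\tilde Q$, so $1+4\tilde g$ is a unit. On both circles, $\|\tilde g-g_{\bx}^\sharp\|<1$.

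\begin{lem}\label{patch}
After enlarging the good Galois cover $Y$, there are a component $Q'$ of $Y$ over $Q$ and a $Q$-morphism $Q'\to\tilde Q$ such that $1+4\tilde g$ is a square on $Q'$.
\end{lem}
\begin{proof}
Consider the \'etale double cover $T^2-T=\tilde g$ of $\tilde Q$. We claim that it splits over all the boundary circles of $Q$. Over $|u-\tilde b|=|2|^\eta$ we have $|\tilde g|\leq|2|^{\eta/7}\Lambda<1$, and Hensel's lemma applies. Over $|u|=\rho$, put $T_0=(\xi_{\bx}+\xi_{\bx}^2+\xi_{\bx}^4)^\sharp$. By \eqref{tail} and \eqref{sharp}, we have
\[
\|T_0^2-T_0-\tilde g\|<1,\qquad\|2T_0\|<1.
\]
So Hensel's lemma applies again.

Choose a $Q$-morphism $Y|_Q\to\tilde Q$ and pull the double cover back to $Y|_Q$. The affinoid $Q$ and the disjoint closed discs $|u|\geq\rho$ and $|u-\tilde b|\leq|2|^\eta$ form an admissible covering of $\bP^1$, and the overlaps are the boundary circles. By the claim, we can glue our cover to the split double cover over these discs. The result is an \'etale double cover of the compactification of $Y$. It is algebraic by GAGA, and it gives a good cover of $U$ by Lemma \ref{lisse} (3). Replace $Y$ by a good Galois cover dominating it.
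\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\sigma\in N$. Choose $r\notin|2|^{\bQ}$ with $1<r<\rho$. The local degrees of $Y$ over the Gauss point of $|u|\leq r$ are divisible by seven. By Lemma \ref{fix}, $\sigma$ fixes all the points above this Gauss point. Since $\sigma$ preserves $Q$, it preserves $Q'$. Thus $\sigma$ acts semilinearly on $\cO(Q')$. This action fixes $u$ and commutes with $\Gal(Q'/Q)$. As $\sigma$ fixes $\tilde y^7$, we have $\sigma\tilde y=\omega^\sharp\tilde y$ for some $\omega\in\bF_8^\times$.

Let $h\in\cO(Q')$ be a square root of $1+4\tilde g$. The group $\Gal(Q'/\tilde Q)$ acts on $h$ and on $\sigma h$ by the same character with values in $\{\pm1\}$. Hence $h\cdot\sigma h$ is a function on $\tilde Q$. Write it as $1-2T$. Then
\[
T^2-T=\tilde g+\sigma\tilde g+4\tilde g\cdot\sigma\tilde g.
\]
We restrict this identity to the circle $|w|=1$, where it gives $\|T\|\leq\Lambda$. Put
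\[
\bx'=\bx+\omega\,\sigma\bx\in H.
\]
Since $\sigma\tilde g=\tilde yf_{\omega\sigma\bx}^\sharp(u)$, the right-hand side of the identity differs from $g_{\bx'}^\sharp$ by a function of norm less than one. Approximating $T$ and using \eqref{sharp}, we find $T'\in C^\flat\langle w,w^{-1}\rangle$ with
\[
\|T'^2+T'+g_{\bx'}\|<1.
\]
By Hensel's lemma, $T'$ can be corrected to an exact solution. Proposition \ref{detect} (2) now gives $x_1=\omega\,\sigma x_1$.

It follows that $\sigma$ fixes $x_1^7$, and hence $\alpha^7$. Every non-zero element of $k_0^{\mathrm{sep}}$ is of the form $\alpha^7$. So $\sigma$ acts trivially on $k_0^{\mathrm{sep}}$, and by continuity on $C^\flat$. Therefore $\sigma=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{completion}]
By the theorem, $\Gal(\bar{\bQ}_2/\bQ_2(i))$ is identified with the decomposition group in $\Gal(\Omega/K)$. Let $F$ be a finite extension of $\bQ_2(i)$, and let $\Omega'\subset\Omega$ be the fixed field of $\Gal(\bar{\bQ}_2/F)$. By Galois theory, $\Omega'\bQ_2=F$. Hence $F$ is the completion of a finite subextension of $\Omega'/K$.
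\end{proof}

\begin{rmk}\label{last}
The prime $2-i$ is used only in Proposition \ref{lattes}, to make the isogeny \'etale. For $S=\{(1+i)\}$, the proof from Corollary \ref{many} onwards applies unchanged once a cover as in Proposition \ref{annulus} is given. However, we do not know any finite \'etale cover of $\bP^1\setminus\{0,1,\infty\}$ over $\bZ[1/2]$ whose geometric monodromy group is not a $2$-group.
\end{rmk}

\end{document}
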